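\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Wc}{\mathcal W}
\newcommand{\cg}{\mathfrak c}
\newcommand{\res}{{\restriction}}
\newcommand{\eps}{\varepsilon}

\title[Weak Bernstein subgroups]{Weak Bernstein subgroups and the Haar measure problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

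\begin{abstract}
We prove in ZFC that every infinite compact group has a subgroup which is not Haar measurable. This answers a question of Saeki and Stromberg, for which a positive answer was known under additional set-theoretic hypotheses. The subgroup is generated by an independent set of Bernstein type, where independence is defined by counting in finite quotients. Our main technical result is that such sets exist without any assumption on the continuum. It implies that every non-discrete locally compact group has at least $2^{2^{\aleph_0}}$ subgroups which are neither Haar measurable nor have the Baire property. We also obtain homogeneous Q-manifolds on which every measurable function is constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Vitali's argument gives nonmeasurable subsets of every infinite compact group, but it does not give nonmeasurable \emph{subgroups}. Hewitt and Ross found such subgroups in the abelian case \cite[(16.13)(d)]{HR63}, and Saeki and Stromberg \cite{SS85} asked whether every infinite compact group has one. Work on this question, known as the Haar measure problem, has taken two routes.

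The first route is algebraic. A subgroup of countably infinite index is never measurable, and neither is a non-open subgroup of finite index, so one looks for these with the help of structure theory. Hern\'andez, Hofmann and Morris \cite{HHM16} settled in this way all compact groups except for a class of metrizable profinite groups whose subgroups of finite index are all open. See also \cite{Th99} and the recent paper \cite{MT26} for subgroups of countable index in Lie groups.

The second route is set-theoretic. Brian and Mislove \cite{BM16} obtained a positive answer if some set of reals of cardinality $<2^{\aleph_0}$ is not null. Prze\'zdziecki, Szewczak and Tsaban \cite{PST19} obtained it from a weak consequence of the continuum hypothesis. These are the best results known to us, and they leave open whether the usual axioms suffice.

We show here that they do (Corollary~\ref{main_cor}). More precisely, every infinite compact group has a proper subgroup of outer Haar measure~$1$, which can be required to contain any given countable set (Theorem~\ref{main}).

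Our starting point is a construction from the work of Belti\c t\u a and Pelletier \cite{BP23} on H-manifolds, that is, quotients of manifolds by free actions of pseudogroups. To produce quotient groups which are smooth in that sense without being Lie groups, they use \emph{Bernstein subgroups}: subgroups which meet every nonempty perfect set and contain none. Assuming the continuum hypothesis, they list the uncountable closed subsets of a separable Banach space and choose points in each of them by transfinite induction, keeping all the chosen points linearly independent over~$\QQ$. They then take the span of half of these points, and independence keeps the other half outside the span. See \cite[Lemma 5.16]{BP23}, where the method is credited to \cite{Kh09}.

In a nonabelian group this induction breaks down. A new generator $x$ may bring a forbidden element $z$ into the subgroup through an equation $w(x)=z$ that has continuum many solutions. In fact, Bernstein subgroups need not exist at all (Example~\ref{alt}). We keep the scheme but change both of its ingredients. We only try to meet the sets which are large in measure or category. And we replace linear independence by a notion based on counting: roughly speaking, $k$ points of a profinite group are independent if their images in the finite quotients $Q$ avoid certain subsets of $Q^k$ of size at most $|Q|^{k-\eps}$. The graph of every word map is such a subset. The decisive fact is that this notion still has an exchange property (Lemma~\ref{exchange}).

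The paper is organized as follows. In Section~\ref{Sect2} we develop this notion of independence, with no reference to groups, and construct independent sets meeting every large set (Theorem~\ref{free}). In Section~\ref{Sect3} we introduce the coordinates in which that result applies to profinite groups and Lie groups. In Section~\ref{Sect4} we solve the Haar measure problem, for all locally compact groups. Section~\ref{Sect5} contains examples, including an application to the quotient manifolds of \cite{BP23} (Proposition~\ref{Qman}). Appendix~\ref{AppA} relates our notion of independence to earlier ones.

\subsection*{General notation}
We work in ZFC and write $\NN=\{1,2,\dots\}$ and $\cg=2^{\aleph_0}$. We fix a free ultrafilter $\Uc$ on $\NN$. Topological groups are Hausdorff, and Lie groups are finite-dimensional and second countable. Measurability in a locally compact group refers to the completion of a left Haar measure, regarded as a Radon measure.

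If $\Gamma$ is a subgroup of $G$, a \emph{word over $\Gamma$} in $k\ge0$ variables is an element $w$ of the free product of $\Gamma$ with the free group of rank $k$. It defines a map $w\colon G^k\to G$.

\section{Independent sets in digit spaces}\label{Sect2}

This section contains the combinatorial part of the proof. We define independence and prove its exchange property (Lemma~\ref{exchange}). We then show that every large set contains continuum many independent points (Lemma~\ref{tree}). These two facts drive the transfinite induction in Theorem~\ref{free}.

\subsection{Thin sequences and the exchange property}

\begin{definition}\label{digit_def}
A \emph{digit space} is a product $\Omega=\prod_{n\in\NN}D_n$ of finite sets for which the cardinalities $q_n$ of the sets $\Omega_n:=D_1\times\cdots\times D_n$ satisfy
\begin{equation}\label{growth}
q_1\ge 2\quad\text{and}\quad q_n\ge q_{n-1}^{\,n}\ \text{ for } n\ge2.
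\end{equation}
We give $\Omega$ the product topology and the product $\PP$ of the uniform probability measures. The projection of $x\in\Omega$ to $\Omega_n$ is denoted by $x\res n$, and we use the same notation for tuples and for sets of tuples. For $u\in\Omega_n$ we put $[u]:=\{x\in\Omega\mid x\res n=u\}$.
\end{definition}

We fix a digit space for the rest of this section. By \eqref{growth} we have $q_n\ge 2^{n!}$, hence
\begin{equation}\label{summable}
\sum_{n}2^{nk}q_n^{-\eps}<\infty\quad\text{for all }k\in\NN\text{ and }\eps>0.
\end{equation}

\begin{definition}\label{thin_def}
A \emph{thin sequence} of arity $k\in\NN$ is a sequence $A=(A_n)_{n\in\NN}$ of subsets $A_n\subseteq\Omega_n^k$ such that, for some $\eps>0$, one has $|A_n|\le q_n^{k-\eps}$ for all sufficiently large $n$. We say that $A$ \emph{captures} a tuple $a\in\Omega^k$ if
$$\{n\in\NN\mid a\res n\in A_n\}\in\Uc.$$
A subset $R\subseteq\Omega^k$ is \emph{thin} if the sequence $(R\res n)_{n\in\NN}$ is thin. This sequence then captures every element of $R$.
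\end{definition}

For instance, the diagonals of the sets $\Omega_n^2$ form a thin sequence, which we denote by~$\Delta$.

For every thin sequence $A$ of arity $k+1\ge2$ we choose, once and for all, a number $\eps=\eps(A)>0$ with $|A_n|\le q_n^{k+1-2\eps}$ for large $n$, and an integer $m=m(A)>k/\eps$. For $u\in\Omega_n^k$ we write $A_n(u):=\{v\in\Omega_n\mid (u,v)\in A_n\}$, and we define
$$A_n^\flat:=\{u\in\Omega_n^k\mid |A_n(u)|>q_n^{1-\eps}\},\qquad
A_n^\sharp:=\bigcup_{u\in\Omega_n^k\setminus A_n^\flat}A_n(u)^m\subseteq\Omega_n^m .$$

\begin{lemma}\label{operations}
The sequences $A^\flat$ and $A^\sharp$ are thin, of arities $k$ and $m$, respectively.
\end{lemma}

\begin{proof}
We have $|A_n^\flat|\,q_n^{1-\eps}\le|A_n|$, hence $|A_n^\flat|\le q_n^{k-\eps}$ for large $n$. Moreover
$$|A_n^\sharp|\le q_n^k\,q_n^{m(1-\eps)}=q_n^{m-(m\eps-k)},$$
and $m\eps-k>0$.
\end{proof}

\begin{definition}\label{indep_def}
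A \emph{thin system} is a countable family $\Ac$ of thin sequences which contains $\Delta$, is closed under permutations of the coordinates, and contains $A^\flat$ and $A^\sharp$ whenever it contains a sequence $A$ of arity at least~$2$.

A subset $S\subseteq\Omega$ is \emph{$\Ac$-independent} if no tuple of pairwise distinct points of $S$ is captured by a member of $\Ac$.
\end{definition}

By iterating the operations in this definition, one sees that every countable family of thin sequences is contained in a thin system. Note also that a set is $\Ac$-independent if and only if all of its finite subsets are.

\begin{lemma}\label{exchange}
Let $\Ac$ be a thin system and let $S,P\subseteq\Omega$ be $\Ac$-independent. Then $S\cup\{x\}$ is $\Ac$-independent for all $x\in P$, with at most $\max(|S|,\aleph_0)$ exceptions.
\end{lemma}

\begin{proof}
Let $x\in P$ be an exception. Then some tuple of distinct points of $S\cup\{x\}$ is captured by a member of $\Ac$. Since both $S$ and $\{x\}$ are independent, this tuple involves $x$ and at least one other point. After permuting the coordinates, we find $k\ge1$, a tuple $a\in S^k$ of distinct points, and $A\in\Ac$ such that $A$ captures $(a,x)$.

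There are at most $\max(|S|,\aleph_0)$ pairs $(a,A)$. It therefore suffices to show that each of them arises from fewer than $m=m(A)$ points of $P$.

Suppose that $x_1,\dots,x_m\in P$ are distinct and that $A$ captures every $(a,x_i)$. Since $S$ is independent, $A^\flat$ does not capture $a$. As $\Uc$ is an ultrafilter, all of the $m+1$ sets
$$\{n\mid a\res n\notin A_n^\flat\},\qquad \{n\mid x_i\res n\in A_n(a\res n)\}\quad(i=1,\dots,m)$$
belong to $\Uc$. For every $n$ in their intersection we have $(x_1,\dots,x_m)\res n\in A_n^\sharp$. Thus $A^\sharp$ captures $(x_1,\dots,x_m)$, which contradicts the independence of $P$.
\end{proof}

\subsection{Large sets}

\begin{definition}\label{large_def}
A Borel probability measure $\nu$ on $\Omega$ is \emph{spread} if there exists $J\in\Uc$ such that, for every $\eta>0$,
\begin{equation}\label{spread}
\max_{u\in\Omega_n}\nu([u])\le q_n^{-1+\eta}\quad\text{for all sufficiently large }n\in J.
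\end{equation}
A Borel set $B\subseteq\Omega$ is \emph{large} if $\nu(B)>0$ for some spread measure $\nu$.
\end{definition}

\begin{lemma}\label{large}
If a Borel set $B\subseteq\Omega$ is not $\PP$-null or is not meager, then it is large.
\end{lemma}

\begin{proof}
The measure $\PP$ is spread, so only the second case needs an argument. If $B$ is not meager, then it contains a set $[u]\cap\bigcap_{j}O_j$, where $u=(e_1,\dots,e_{n_0})\in\Omega_{n_0}$ and $O_1\supseteq O_2\supseteq\cdots$ are dense open sets.

We choose recursively integers $n_j>n_{j-1}$ and digits $e_n\in D_n$, for $n$ in the block $I_j:=\{n_{j-1}+1,\dots,n_j\}$, such that every $x\in\Omega$ with $x_n=e_n$ for all $n\in I_j$ belongs to $O_j$. To do so, go through the finitely many elements of $\Omega_{n_{j-1}}$ and lengthen the string of digits once for each of them, using that $O_j$ is dense and open.

Either the union of the blocks with odd index or the union of the blocks with even index belongs to $\Uc$. Call that union $J$. Let $\nu$ be the product of the uniform measures on $D_n$ for $n\in J$ and the point masses at $e_n$ for $n\notin J$. Then $\nu$-almost every point lies in $[u]$ and in infinitely many of the sets $O_j$, hence in all of them. Thus $\nu(B)=1$. For $n\in J$ and $v\in\Omega_n$, we obtain from \eqref{growth}
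$$\nu([v])\le |D_n|^{-1}=q_{n-1}/q_n\le q_n^{-1+1/n}.$$
Hence $\nu$ is spread.
\end{proof}

The next lemma is a form of Mycielski's theorem on independent perfect sets \cite{My67}. We include a proof adapted to our setting.

\begin{lemma}\label{tree}
If $\Ac$ is a thin system, then every large set $B\subseteq\Omega$ contains an $\Ac$-independent set of cardinality $\cg$.
\end{lemma}

\begin{proof}
By inner regularity there are a spread measure $\nu$ and a compact set $K\subseteq B$ with $\nu(K)>0$. The normalized restriction of $\nu$ to $K$ is again spread, so we may assume $\nu(K)=1$. Let $J\in\Uc$ be as in Definition~\ref{large_def}.

We attach to every binary string $s$ of length $n$ a random element $Y_s\in\Omega_n$ with $\nu([Y_s])>0$. For the empty string, $Y_s$ is the empty sequence and $[Y_s]=\Omega$. Given the values at all strings of length at most $n$, the variables $Y_{si}$, with $s\in\{0,1\}^n$ and $i\in\{0,1\}$, are chosen independently. Here $Y_{si}$ equals a given extension $v\in\Omega_{n+1}$ of $Y_s$ with probability $\nu([v])/\nu([Y_s])$.

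For $\sigma\in\{0,1\}^\NN$ let $y_\sigma\in\Omega$ be the point with $y_\sigma\res n=Y_{\sigma\res n}$ for all $n$. Every neighbourhood of $y_\sigma$ has positive $\nu$-measure, hence $y_\sigma\in K$.

Now fix $l\in\NN$ and $A\in\Ac$ of arity $k$, with $|A_n|\le q_n^{k-\eps}$ for large $n$. Let $c>0$ be the least nonzero value of $\nu([u])$ for $u\in\Omega_l$. Consider strings $s_1,\dots,s_k$ of length $n\ge l$ whose initial segments of length $l$ are pairwise distinct. Conditionally on the values at level $l$, the variables $Y_{s_1},\dots,Y_{s_k}$ are independent. Since the transition probabilities telescope, each of these variables takes any given value $v\in\Omega_n$ with conditional probability at most $\nu([v])/c$. Using \eqref{spread} with $\eta=\eps/(2k)$, we obtain for all large $n\in J$
$$\operatorname{Prob}\bigl((Y_{s_1},\dots,Y_{s_k})\in A_n\bigr)\le q_n^{k-\eps}\,c^{-k}\,q_n^{-k+\eps/2}=c^{-k}q_n^{-\eps/2}.$$
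There are at most $2^{nk}$ such tuples of strings. By \eqref{summable} and the Borel--Cantelli lemma, almost surely there are only finitely many $n\in J$ for which one of them satisfies $(Y_{s_1},\dots,Y_{s_k})\in A_n$.

We select an outcome for which this holds for all of the countably many pairs $(l,A)$. Let $\sigma_1,\dots,\sigma_k\in\{0,1\}^\NN$ be distinct and let $A\in\Ac$ have arity $k$. The initial segments of the $\sigma_i$ of some length $l$ are distinct, so $(y_{\sigma_1},\dots,y_{\sigma_k})\res n\in A_n$ for only finitely many $n\in J$. Since $J\in\Uc$ and $\Uc$ is free, $A$ does not capture this tuple.

For $A=\Delta$ this shows that the map $\sigma\mapsto y_\sigma$ is injective. Its image is therefore an $\Ac$-independent subset of $B$ of cardinality $\cg$.
\end{proof}

\subsection{Independent sets meeting every large set}

We can now run the transfinite induction.

\begin{theorem}\label{free}
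Let $\Rc$ be a countable family of thin subsets of finite powers of a digit space $\Omega$. Then there exist pairwise disjoint sets $S_\xi\subseteq\Omega$, for $\xi<\cg$, each of cardinality $\cg$, with the following properties:
\begin{enumerate}[{\rm(i)}]
\item\label{free1} Every $S_\xi$ meets every large subset of $\Omega$.
\item\label{free2} No tuple of pairwise distinct points of $\bigcup_{\xi<\cg}S_\xi$ belongs to a member of $\Rc$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a thin system $\Ac$ containing $(R\res n)_{n\in\NN}$ for every $R\in\Rc$. There are exactly $\cg$ large Borel sets. Hence the pairs consisting of a large set and an ordinal $\xi<\cg$ can be listed as $(B_\alpha,\xi_\alpha)$, for $\alpha<\cg$.

We choose distinct points $x_\alpha\in B_\alpha$ such that $\{x_\beta\mid\beta\le\alpha\}$ is $\Ac$-independent for every $\alpha$. Suppose that this has been done below $\alpha$. Then $S:=\{x_\beta\mid\beta<\alpha\}$ is $\Ac$-independent, since its finite subsets are, and $\max(|S|,\aleph_0)<\cg$. By Lemma~\ref{tree} there is an $\Ac$-independent set $P\subseteq B_\alpha$ of cardinality $\cg$. By Lemma~\ref{exchange} there is $x_\alpha\in P\setminus S$ for which $S\cup\{x_\alpha\}$ is $\Ac$-independent. This completes the induction step.

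The sets $S_\xi:=\{x_\alpha\mid\xi_\alpha=\xi\}$ are disjoint, have cardinality $\cg$, and satisfy \eqref{free1}. Their union is $\Ac$-independent, which implies \eqref{free2}.
\end{proof}

\section{Digit charts on profinite groups and Lie groups}\label{Sect3}

To apply Theorem~\ref{free} in a group, we need coordinates in which the graphs of word maps are thin. We construct them here for the two classes of groups to which the general case will be reduced.

\begin{definition}\label{chart_def}
A \emph{digit chart} of a second countable locally compact group $G$ is a continuous map $\theta\colon\Omega\to G$, defined on a digit space, with the following properties:
\begin{enumerate}[{\rm(a)}]
\item\label{chart_a} There is a nonempty open set $V\subseteq G$ such that $\theta^{-1}(B)$ is large for every Borel set $B\subseteq V$ which has positive Haar measure or is not meager.
\item\label{chart_b} For every word $w$ over $G$ in $k\ge0$ variables, the set
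$$R_w:=\{(x_0,\dots,x_k)\in\Omega^{k+1}\mid \theta(x_0)=w(\theta(x_1),\dots,\theta(x_k))\}$$
is thin.
\end{enumerate}
\end{definition}

\begin{proposition}\label{chart_prof}
Every infinite metrizable profinite group $G$ has a digit chart.
\end{proposition}

\begin{proof}
Choose open normal subgroups $G=N_0\supseteq N_1\supseteq\cdots$ with trivial intersection. Since $G$ is infinite, we may pass to a subsequence and assume that the indices $q_n:=[G:N_n]$ satisfy \eqref{growth}. Let $D_n\subseteq N_{n-1}$ be a set of representatives for $N_{n-1}/N_n$, and define
$$\theta\colon\Omega=\prod_nD_n\to G,\qquad\theta(d_1,d_2,\dots):=\lim_{n\to\infty}d_1d_2\cdots d_n.$$
The map $(d_1,\dots,d_n)\mapsto d_1\cdots d_nN_n$ is a bijection $\Omega_n\to G/N_n$. Hence $\theta$ is a homeomorphism which takes the sets $[u]$, for $u\in\Omega_n$, onto the cosets of $N_n$. It carries $\PP$ to the normalized Haar measure. By Lemma~\ref{large}, condition \eqref{chart_a} holds with $V=G$.

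Since $N_n$ is normal, the class of $w(g_1,\dots,g_k)$ modulo $N_n$ depends only on the classes of $g_1,\dots,g_k$. Thus, for $(x_0,\dots,x_k)\in R_w$, the element $x_0\res n$ is determined by $(x_1,\dots,x_k)\res n$. It follows that $|R_w\res n|\le q_n^k$, which gives \eqref{chart_b}.
\end{proof}

\begin{proposition}\label{chart_Lie}
Every Lie group $G$ of dimension $d\ge1$ has a digit chart.
\end{proposition}

\begin{proof}
Put $\ell_0:=0$, and for $n\in\NN$ put $\ell_n:=n!$ and $D_n:=\{0,1,\dots,2^{\ell_n-\ell_{n-1}}-1\}^d$. Then $q_n=2^{d\ell_n}$, so $\Omega=\prod_nD_n$ is a digit space. Define
$$\rho\colon\Omega\to[0,1]^d,\qquad\rho(x):=\sum_n2^{-\ell_n}x_n.$$
The sets $\rho([u])$, for $u\in\Omega_n$, are the $q_n$ closed dyadic cubes of side $2^{-\ell_n}$. The map $\rho$ is continuous and carries $\PP$ to the Lebesgue measure. It restricts to a homeomorphism from a dense $G_\delta$ subset of $\Omega$ onto the dense $G_\delta$ set of points without dyadic rational coordinates.

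Let $\varphi$ be a diffeomorphism from an open neighbourhood of $[0,1]^d$ in $\RR^d$ onto an open subset of $G$, and put $\theta:=\varphi\circ\rho$. The Haar measure has a positive continuous density in the coordinates $\varphi$. By Lemma~\ref{large}, condition \eqref{chart_a} holds with $V=\varphi((0,1)^d)$.

Now let $w$ be a word in $k$ variables, and let $E$ be the compact set of all points $(t_1,\dots,t_k)\in([0,1]^d)^k$ with $w(\varphi(t_1),\dots,\varphi(t_k))\in\varphi([0,1]^d)$. The map
$$(t_1,\dots,t_k)\mapsto\varphi^{-1}\bigl(w(\varphi(t_1),\dots,\varphi(t_k))\bigr)$$
is smooth on a neighbourhood of $E$. Hence it is Lipschitz on $E$ for the maximum norms, with some constant $C$.

Consider the tuples $(x_0,\dots,x_k)\in R_w$ with a given value of $(x_1,\dots,x_k)\res n$. The corresponding points $\rho(x_0)$ form a set of diameter at most $C2^{-\ell_n}$, and such a set meets at most $(C+2)^d$ of the above cubes. Therefore $|R_w\res n|\le(C+2)^dq_n^k$, which gives \eqref{chart_b}.
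\end{proof}

\section{Weak Bernstein subgroups of locally compact groups}\label{Sect4}

In this section we obtain the main results, Theorem~\ref{main} and Corollary~\ref{main_cor}. We first treat groups with a digit chart, and then pass to the general case by taking quotients.

\subsection{Groups with a digit chart}

\begin{definition}\label{wB_def}
Let $G$ be a $\sigma$-compact locally compact group. A subset of $G$ is \emph{thick} if it meets every compact set of positive Haar measure and every nonmeager $G_\delta$ set. A \emph{weak Bernstein subgroup} of $G$ is a subgroup $H$ for which both $H$ and $G\setminus H$ are thick.
\end{definition}

\begin{lemma}\label{nonmeas}
Let $G$ be a $\sigma$-compact locally compact group.
\begin{enumerate}[{\rm(i)}]
\item\label{nonmeas1} If $E\subseteq G$ and $G\setminus E$ are both thick, then $E$ is not measurable and does not have the Baire property.
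\item\label{nonmeas2} Every proper thick subgroup of $G$ is a weak Bernstein subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{nonmeas1} If $E$ is measurable, then $E$ or its complement has positive measure. By inner regularity, that set contains a compact set of positive measure, which the other set does not meet. If $E$ has the Baire property, then $E$ or its complement contains a nonmeager $G_\delta$ set, and we reach the same contradiction.

\eqref{nonmeas2} The complement of a proper subgroup contains one of its left cosets, and left translates of thick sets are thick.
\end{proof}

Below, $\mathcal I$ denotes the set of nonempty proper subsets of $\cg$.

\begin{proposition}\label{construction}
Let $G$ be a second countable locally compact group with a digit chart $\theta\colon\Omega\to G$, and let $\Gamma\subseteq G$ be a countable dense subgroup. Let $(S_\xi)_{\xi<\cg}$ be given by Theorem~\ref{free}, for a family $\Rc$ which contains $R_w$ for every word $w$ over $\Gamma$. Then the groups
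$$H_I:=\Bigl\langle\Gamma\cup\bigcup_{\xi\in I}\theta(S_\xi)\Bigr\rangle\qquad(I\in\mathcal I)$$
are weak Bernstein subgroups of index $\cg$, and $H_I\subseteq H_{I'}$ if and only if $I\subseteq I'$.
\end{proposition}

\begin{proof}
Let $B\subseteq G$ be a Borel set which has positive measure or is not meager, and let $V$ be as in Definition~\ref{chart_def}. The countably many sets $\gamma^{-1}V$, for $\gamma\in\Gamma$, cover $G$. Hence some $\gamma B\cap V$ has positive measure or is not meager. Its preimage under $\theta$ is large, so for $\xi\in I$ there is $x\in S_\xi$ with $\theta(x)\in\gamma B$. Then $\gamma^{-1}\theta(x)\in H_I\cap B$. Thus $H_I$ is thick.

Put $S:=\bigcup_{\xi<\cg}S_\xi$. We claim that
\begin{equation}\label{notin}
\theta(x)\notin\bigl\langle\Gamma\cup\theta(S\setminus\{x\})\bigr\rangle\quad\text{for every }x\in S.
\end{equation}
Otherwise $\theta(x)=w(\theta(x_1),\dots,\theta(x_k))$ for a word $w$ over $\Gamma$ and distinct points $x_1,\dots,x_k\in S\setminus\{x\}$. Then $(x,x_1,\dots,x_k)\in R_w$, contrary to Theorem~\ref{free}\eqref{free2}.

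If $\xi\notin I$, then \eqref{notin} shows that the elements $\theta(x)$, for $x\in S_\xi$, lie outside $H_I$ and in pairwise distinct left cosets of $H_I$. This proves the assertion on inclusions. Since $|G|\le\cg$, it also shows that $H_I$ has index $\cg$. Lemma~\ref{nonmeas}\eqref{nonmeas2} completes the proof.
\end{proof}

\subsection{The general case}

Recall that a locally compact group is \emph{almost connected} if its quotient by the identity component is compact. Such groups are $\sigma$-compact, and they include all compact groups.

\begin{lemma}\label{quotient}
Every non-discrete almost connected locally compact group $G$ has a compact normal subgroup $N$ for which $G/N$ is an infinite metrizable profinite group or a Lie group of positive dimension.
\end{lemma}

\begin{proof}
By the Gleason--Yamabe theorem \cite[\S4.6]{MZ55}, every identity neighbourhood of $G$ contains a compact normal subgroup $N$ for which $G/N$ is a Lie group. If one of these quotients has positive dimension, we are done.

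Otherwise they are all discrete and almost connected, hence finite. Then $G$ is compact and has a basis of identity neighbourhoods consisting of open normal subgroups. As $G$ is not discrete, there is a strictly decreasing sequence of such subgroups, and we let $N$ be its intersection.
\end{proof}

\begin{lemma}\label{pullback}
Let $N$ be a compact normal subgroup of a $\sigma$-compact locally compact group $G$, with quotient map $\pi\colon G\to G/N$. If $E\subseteq G/N$ is thick, then so is $\pi^{-1}(E)$.
\end{lemma}

\begin{proof}
Since $\pi$ is proper, it carries a Haar measure of $G$ to a Haar measure of $G/N$. So if $K\subseteq G$ is compact of positive measure, then so is $\pi(K)$. Hence $\pi(K)$ meets $E$, and $K$ meets $\pi^{-1}(E)$.

Now let $B\subseteq G$ be a nonmeager $G_\delta$ set. It suffices to find a nonmeager $G_\delta$ set inside $\pi(B)$. We have $B\supseteq W_0\cap\bigcap_{j\ge1}O_j$, where $W_0$ is nonempty, open and relatively compact, and each $O_j$ is open and dense.

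Put $\Wc_0:=\{W_0\}$. For every $W\in\Wc_{j-1}$, choose a maximal family of nonempty open sets $W'$ with $\overline{W'}\subseteq W\cap O_j$ whose images $\pi(W')$ are pairwise disjoint. By maximality, the union of these images is dense in $\pi(W)$. Let $\Wc_j$ be the union of the chosen families.

By induction, the members of $\Wc_j$ have pairwise disjoint images, whose union $V_j$ is open and dense in $\pi(W_0)$. Thus $\bigcap_jV_j$ is a nonmeager $G_\delta$ set. For each of its points $y$ and each $j$ there is a unique $W_j\in\Wc_j$ with $y\in\pi(W_j)$, and uniqueness gives $\overline{W_j}\subseteq W_{j-1}\cap O_j$. The nonempty compact sets $\overline{W_j}\cap\pi^{-1}(y)$ decrease, and their intersection lies in $B$. Hence $y\in\pi(B)$.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a non-discrete almost connected locally compact group, for instance an infinite compact group, and let $C\subseteq G$ be countable. Then there is a family $(H_I)_{I\in\mathcal I}$ of weak Bernstein subgroups of $G$, each containing $C$ and of index $\cg$, such that $H_I\subseteq H_{I'}$ if and only if $I\subseteq I'$.
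\end{theorem}

\begin{proof}
Let $\pi\colon G\to G/N$ be the quotient map given by Lemma~\ref{quotient}. By Proposition~\ref{chart_prof} or Proposition~\ref{chart_Lie}, the group $G/N$ has a digit chart. Choose a countable dense subgroup $\Gamma\subseteq G/N$ containing $\pi(C)$. There are only countably many words over $\Gamma$, so Proposition~\ref{construction} applies. By Lemma~\ref{pullback}, the preimages under $\pi$ of the resulting subgroups have the required properties.
\end{proof}

\begin{corollary}\label{main_cor}
Every infinite compact group has a subgroup of inner Haar measure $0$ and outer Haar measure $1$. Every non-discrete locally compact group has at least $2^{\cg}$ subgroups which are not Haar measurable and do not have the Baire property.
\end{corollary}

\begin{proof}
In a compact group, neither a weak Bernstein subgroup nor its complement contains a compact set of positive measure. This gives the first assertion.

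By van Dantzig's theorem, applied to the quotient by the identity component, a non-discrete locally compact group $G$ has an open almost connected subgroup $G_1$. This subgroup is again non-discrete. By Theorem~\ref{main} and Lemma~\ref{nonmeas}, it has $2^\cg$ subgroups which are not measurable and do not have the Baire property in $G_1$. Since $G_1$ is open and its Haar measure is the restriction of that of $G$, the same holds in $G$.
\end{proof}

\begin{remark}\label{comparison}
We add some comments on the relation to earlier results.
\begin{enumerate}
\item The new case of the Haar measure problem is that of the profinite groups left open in \cite{HHM16}. For these the proof uses only Section~\ref{Sect2}, Proposition~\ref{chart_prof}, Lemma~\ref{nonmeas} and Proposition~\ref{construction}. It needs no information on the structure of the finite quotients.
\item Subgroups without the Baire property were already known in ZFC. Po\'or \cite{Po21}, extending work of Ros\l anowski and Shelah \cite{RS18}, constructed a null nonmeager subgroup in every non-discrete locally compact group. Being null, those subgroups are measurable. The category part of Corollary~\ref{main_cor} adds only that one subgroup can fail both properties.
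\item For second countable groups the number $2^\cg$ is optimal, since it is the number of all subsets.
\end{enumerate}
\end{remark}

\section{Examples of weak Bernstein subgroups and their quotients}\label{Sect5}

We first show that the word ``weak'' cannot be removed from Theorem~\ref{main}. We then return to the setting of \cite{BP23} and show that, in a Lie group, the quotient by a weak Bernstein subgroup can have a smooth structure.

\begin{example}\label{alt}
Let $G$ be the product of the alternating groups $\operatorname{Alt}(n)$ for $n\ge5$. It is topologically finitely generated, so all of its subgroups of finite index are open \cite{NS07}. By Theorem~\ref{main} it has $2^\cg$ weak Bernstein subgroups. We claim that it has no Bernstein subgroup.

Suppose that a subgroup $H$ meets every nonempty perfect set. The centralizer $Z(a)$ of any $a\in G$ is an infinite product of nontrivial finite groups, so its cosets are perfect. If $a\in H$ and $g\in G$, we can thus choose $h\in H\cap gZ(a)$, and then $gag^{-1}=hah^{-1}\in H$. Hence $H$ is normal.

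The elements all of whose coordinates are nontrivial form a perfect set, so $H$ contains one of them. The conjugacy class of that element is perfect and is contained in $H$. Thus $H$ is not a Bernstein subgroup.

The same argument on centralizers shows that the abstractly simple group $\operatorname{SO}(3)$ has no Bernstein subgroup.
\end{example}

Recall from \cite{Ba73} and \cite[Ex. 2.8]{BP23} that a surjection $\pi\colon M\to S$ from a manifold onto a set is a \emph{Q-atlas} if it satisfies two conditions. First, any two points in a fibre are related by a local diffeomorphism which preserves $\pi$. Second, any two smooth maps $f,h$ into $M$ with $\pi\circ f=\pi\circ h$ agree on an open, possibly empty, set and nowhere else. The set $S$ is then called a Q-manifold, and it is in particular an H-manifold.

\begin{proposition}\label{Qman}
Every Lie group $G$ of positive dimension has a totally disconnected weak Bernstein subgroup $H$. The quotient map $\pi\colon G\to G/H$ is then a Q-atlas, and a function $F\colon G/H\to\RR$ is constant whenever $F\circ\pi$ is Haar measurable.
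\end{proposition}

\begin{proof}
We use the chart $\theta=\varphi\circ\rho$ from the proof of Proposition~\ref{chart_Lie}, and a countable dense subgroup $\Gamma$. Let $f_1,\dots,f_r$ be smooth real functions which separate the points of $G$. By Sard's theorem there is a countable dense set $C\subseteq\RR$ consisting of regular values of all the functions $f_j\circ w\colon G^k\to\RR$, where $w$ runs over the words over $\Gamma$. For $k=0$ this means that $C\cap f_j(\Gamma)=\emptyset$.

For $k\ge1$ and $c\in C$, the equation $f_j(w(\varphi(t_1),\dots,\varphi(t_k)))=c$ defines in $[0,1]^{dk}$ a compact subset of a smooth hypersurface. Such a set meets $O(2^{\ell(dk-1)})$ dyadic cubes of side $2^{-\ell}$. Its preimage $Z\subseteq\Omega^k$ therefore satisfies $|Z\res n|=O(q_n^{k-1/d})$, so it is thin.

We include these countably many sets in the family $\Rc$ of Proposition~\ref{construction}, and we let $H$ be one of the resulting subgroups. Every element of $H$ is the value of a word over $\Gamma$ at the images of distinct points of $\bigcup_\xi S_\xi$. Hence $f_j(H)\cap C=\emptyset$ for all $j$, by Theorem~\ref{free}\eqref{free2}. It follows that every $f_j$ is constant on each connected subset of $H$, so $H$ is totally disconnected.

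The right translations by elements of $H$ give the first property of a Q-atlas. If $\pi\circ f=\pi\circ h$, then $t\mapsto f(t)^{-1}h(t)$ is a continuous map from a manifold into $H$. It is thus locally constant, which gives the second property.

Finally, if $F$ is not constant, then for some $c\in\RR$ both $\{F\circ\pi\le c\}$ and its complement contain a left coset of $H$. Both sets are then thick, so $F\circ\pi$ is not measurable by Lemma~\ref{nonmeas}\eqref{nonmeas1}.
\end{proof}

Thus $G/H$ has continuum many points and is locally modelled on $G$, although it carries no nonconstant measurable function. By contrast, the Q-manifold $\RR/\QQ$ has trivial topology, but the indicator functions of its points are measurable.

\appendix

\section{Thin sequences versus other notions of independence}\label{AppA}

The following comparisons are not used in the proofs. They indicate where the ingredients of Section~\ref{Sect2} come from.

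\subsection{Linear independence and equations}
In \cite[Lemma 5.16]{BP23} a new point destroys independence only if it lies in the rational span of the earlier points, and that span has small cardinality. In the transfinite construction of \cite{PST19} the points to be avoided fill null sets defined by equations, and a set-theoretic hypothesis ensures that these null sets leave enough room.

Lemma~\ref{exchange} restores a cardinality argument. It gives no bound on the set of all bad points, only on its intersection with another independent set. It is also essential that the elements to be kept outside the subgroup belong to the same independent set as the generators.

\subsection{Dimension and information}
The definition of independence was suggested by the coarse pseudofinite dimension \cite{Hr13} and by the symmetry of information for Kolmogorov complexity \cite{ZL70}. Informally, the truncation $a\res n$ of a $k$-tuple holds at most $k\log_2q_n$ bits. It therefore cannot supply $\eps\log_2q_n$ bits about each of more than $k/\eps$ independent points. The operations $A\mapsto A^\flat$ and $A\mapsto A^\sharp$ express this observation by counting.

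The use of an ultrafilter on the levels of a tower of finite quotients also appears in \cite{RS18} and \cite{Po21}, and the block argument in Lemma~\ref{large} is the familiar one from the study of nonmeager filters. In our proof the main role of the ultrafilter is to make $m$ captured tuples be captured at the same levels.

\begin{thebibliography}{HHM16}

\bibitem[Ba73]{Ba73}
R.~Barre, De quelques aspects de la th\'eorie des Q-vari\'et\'es diff\'erentielles et analytiques. \emph{Ann. Inst. Fourier} \textbf{23} (1973), no.~3, 227--312.

\bibitem[BP23]{BP23}
D.~Belti\c t\u a, F.~Pelletier, Smooth Banach structure on orbit spaces and leaf spaces. Preprint, arXiv, May 2023.

\bibitem[BM16]{BM16}
W.~R.~Brian, M.~W.~Mislove, Every compact group can have a non-measurable subgroup. \emph{Topology Appl.} \textbf{210} (2016), 144--146.

\bibitem[HHM16]{HHM16}
S.~Hern\'andez, K.~H.~Hofmann, S.~A.~Morris, Nonmeasurable subgroups of compact groups. \emph{J. Group Theory} \textbf{19} (2016), 179--189.

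\bibitem[HR63]{HR63}
E.~Hewitt, K.~A.~Ross, \emph{Abstract harmonic analysis, Vol.~I}. Springer, 1963.

\bibitem[Hr13]{Hr13}
E.~Hrushovski, On pseudo-finite dimensions. \emph{Notre Dame J. Form. Log.} \textbf{54} (2013), 463--495.

\bibitem[Kh09]{Kh09}
A.~B.~Kharazishvili, \emph{Topics in measure theory and real analysis}. Atlantis Press, 2009.

\bibitem[MT26]{MT26}
N.~Monod, A.~Thom, Lie groups are countably representable. Preprint, arXiv:2610.18464.

\bibitem[MZ55]{MZ55}
D.~Montgomery, L.~Zippin, \emph{Topological transformation groups}. Interscience, 1955.

\bibitem[My67]{My67}
J.~Mycielski, Algebraic independence and measure. \emph{Fund. Math.} \textbf{61} (1967), 165--169.

\bibitem[NS07]{NS07}
N.~Nikolov, D.~Segal, On finitely generated profinite groups, I: strong completeness and uniform bounds. \emph{Ann. of Math.} \textbf{165} (2007), 171--238.

\bibitem[Po21]{Po21}
M.~Po\'or, Answer to a question of Ros\l anowski and Shelah. \emph{J. Math. Log.} \textbf{21} (2021), no.~3.

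\bibitem[PST19]{PST19}
A.~J.~Prze\'zdziecki, P.~Szewczak, B.~Tsaban, The Haar measure problem. \emph{Proc. Amer. Math. Soc.} \textbf{147} (2019), 1051--1057.

\bibitem[RS18]{RS18}
A.~Ros\l anowski, S.~Shelah, Small-large subgroups of the reals. \emph{Math. Slovaca} \textbf{68} (2018), 473--484.

\bibitem[SS85]{SS85}
S.~Saeki, K.~Stromberg, Measurable subgroups and non-measurable characters. \emph{Math. Scand.} \textbf{57} (1985), 359--374.

\bibitem[Th99]{Th99}
S.~Thomas, Infinite products of finite simple groups II. \emph{J. Group Theory} \textbf{2} (1999), 401--434.

\bibitem[ZL70]{ZL70}
A.~K.~Zvonkin, L.~A.~Levin, The complexity of finite objects and the development of the concepts of information and randomness by means of the theory of algorithms. \emph{Russian Math. Surveys} \textbf{25} (1970), no.~6, 83--124.

\end{thebibliography}

\end{document}
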